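\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\val}{val}
\def\op{\operatorname}

\begin{document}

\title[Unbounded cubical dimension]
{Hyperbolic $3$-manifold groups have unbounded cubical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary~57K32, Secondary~20F65, 20E42}
\keywords{3-manifold, boundary slope, Dehn filling, CAT(0) cube complex, Bruhat-Tits building}

\begin{abstract}
By a theorem of Hatcher, actions on trees detect only finitely many slopes on the boundary torus of a $3$-manifold.
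We prove the same finiteness for actions on $\op{CAT}(0)$ cube complexes of any bounded dimension.
It follows that the cubical dimension of the Dehn fillings of a one-cusped hyperbolic $3$-manifold tends to infinity.
In particular, no fixed dimension suffices to cubulate all closed hyperbolic $3$-manifold groups.
The proof compares an $n$-dimensional cube complex with the Bruhat-Tits building of $\op{SL}_{8n}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns actions of $3$-manifold groups on complexes of dimension greater than one.
Culler and Shalen~\cite{CS} obtained essential surfaces from actions on the tree of $\op{SL}_2$, and Hara and Kitayama~\cite{HK} replaced the tree by the Bruhat-Tits building of $\op{SL}_N$.
Friedl, Kitayama and Nagel~\cite{FKN} showed that these buildings detect every connected essential surface, provided that $N$ may be taken large.
Their proof rests on the work of Agol~\cite{A} and Wise~\cite{W} on another class of higher-dimensional analogues of trees, the $\op{CAT}(0)$ cube complexes.
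The input for Agol's theorem is that the fundamental group of every closed hyperbolic $3$-manifold acts properly and cocompactly on such a complex.
This is due to Bergeron and Wise~\cite{BW}, who used the surfaces of Kahn and Markovic~\cite{KM} and the construction of Sageev~\cite{Sa}.
It comes with no control on the dimension.

The \textit{cubical dimension} of a group is the least dimension of a $\op{CAT}(0)$ cube complex on which it acts properly.
All actions are by cubical automorphisms, and we assume neither cocompactness nor local finiteness.

\begin{q} \label{q_dim}
Is the cubical dimension of closed hyperbolic $3$-manifold groups bounded?
\end{q}

The closest earlier result is due to Li~\cite{Li}.
He proved that a knot manifold without closed essential surfaces has only finitely many Dehn fillings which admit a nonpositively curved cubing.
This concerns cube structures on the manifold itself, and so dimension $3$.
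Outside the class of $3$-manifold groups, Jankiewicz~\cite{J} constructed small cancellation groups of arbitrarily large cubical dimension.
We are not aware of an earlier example of a closed hyperbolic $3$-manifold group of cubical dimension greater than $3$.

We answer Question~\ref{q_dim} by way of boundary slopes.
Throughout, $M$ denotes a compact connected orientable $3$-manifold whose boundary is a torus, and $\mu, \lambda$ is a basis of $\pi_1 \partial M$.
A \textit{slope} is a primitive element $\alpha = \mu^p \lambda^q$ up to inversion, and we put $|\alpha| = \max\{|p|, |q|\}$.
We say that \textit{$\alpha$ is detected in dimension $n$} if $\pi_1 M$ acts on a $\op{CAT}(0)$ cube complex of dimension at most $n$ so that $\alpha$ fixes a point but $\pi_1 \partial M$ does not.
For $n = 1$ this is the usual way in which an action on a tree exhibits the boundary slope of an essential surface, and Hatcher~\cite{Ha} proved that there are only finitely many such slopes.
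Our main theorem extends this to every dimension.

\begin{thm} \label{thm_main}
There is a constant $C = C(M, \mu, \lambda)$ such that every slope $\alpha$ detected in dimension $n$ satisfies $|\alpha| \leq C^{n^3}$.
In particular, only finitely many slopes are detected in each dimension.
\end{thm}

Applied to the Dehn fillings $M(\alpha)$, the theorem gives a negative answer to Question~\ref{q_dim}.

\begin{cor} \label{cor_dim}
Suppose that the interior of $M$ has a complete hyperbolic metric of finite volume.
Then there is $c > 0$ such that, for all but finitely many slopes $\alpha$, the manifold $M(\alpha)$ is hyperbolic and $\pi_1 M(\alpha)$ has cubical dimension at least
\[ c \, (\log |\alpha|)^{1/3}. \]
\end{cor}

For example, the $1/q$-surgeries on the figure-eight knot with $q$ large are hyperbolic integral homology spheres.
They have volume less than $2.03$, and their fundamental groups are generated by two elements.
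By Corollary~\ref{cor_dim} their cubical dimensions tend to infinity.

The second application is to immersed surfaces.
Baker~\cite{Ba} showed that these can realize infinitely many boundary slopes.
Li~\cite{Li} recovered finiteness for surfaces with the $4$-plane property of Hass and Scott~\cite{HS}, again when $M$ has no closed essential surface.
We remove both restrictions.
The definitions are recalled in Subsection~\ref{subsec_cor}.

\begin{cor} \label{cor_planes}
Suppose that $\partial M$ is incompressible.
For every $k$, the essential immersed surfaces in $M$ with the $k$-plane property realize only finitely many boundary slopes.
\end{cor}

The proof of Theorem~\ref{thm_main} follows \cite{FKN} in turning walls into lattices over a valuation ring.
In \cite{FKN} this is done by inducing a representation from a finite cover, so that the rank depends on the degree of the cover.
We need a rank which depends only on the dimension $n$, and for this we give up the representation.
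We let a variable $t$ act on formal sums of half-spaces by a generic triangular matrix, and we let $\pi_1 M$ permute the entries of this matrix.
The resulting module is infinite-dimensional, but any four translates of a suitable submodule can be modeled on four lattices in a vector space of dimension $8n$.
Valuations of determinants then give an invariant function satisfying the tropical Pl\"ucker relations.
On a fixed finite complex these relations define finitely many linear spaces, and each of them is isotropic for a symplectic form read off from the boundary torus.

Several of the ingredients are borrowed.
Finiteness by isotropy is Hatcher's idea.
The cochain of Section~\ref{sec_pl} is a tropical version of the $K_2$-class of Fock and Goncharov~\cite{FG}, which was applied to $3$-manifolds in \cite{DGG}; see \cite{GTZ} for the related Ptolemy coordinates and \cite{CCGLS} for $\op{SL}_2$.
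Extremal valuations of determinants on lattices appear in \cite{Ka, Le}, and the relations they satisfy are those of valuated matroids~\cite{DW}.
Generic nilpotent matrices supported on a partial order were studied by Gansner~\cite{Ga}, and Dilworth's theorem was applied to half-spaces in \cite{BCGNW}.
The new step is the passage from an arbitrary action on a cube complex to such a function, with a rank depending only on the dimension and with exact control at the boundary.

Section~\ref{sec_lat} collects what we need on half-spaces, lattices and semilinear maps.
In Section~\ref{sec_pl} we introduce Pl\"ucker functions and bound their slopes.
Theorem~\ref{thm_main} and its corollaries are proved in Section~\ref{sec_proof}.

\section{Cube complexes and lattices} \label{sec_lat}

\subsection{Half-spaces} \label{subsec_half}

Let $X$ be a $\op{CAT}(0)$ cube complex of dimension at most $n$, with its $\op{CAT}(0)$ metric.
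We use the following standard facts, for which see \cite{Sa}.
The complement of a hyperplane consists of two open convex sets, called \textit{half-spaces}, and the complement of a half-space is also convex.
A geodesic segment meets only finitely many hyperplanes.
A family of pairwise intersecting hyperplanes has at most $n$ members.

For a point $x \in X$, not necessarily a vertex, let $D_x$ be the set of half-spaces containing $x$.
The distance between $x$ and $y$ is bounded in terms of $n$ and the size of the symmetric difference of $D_x$ and $D_y$.

\begin{lem} \label{lem_chains}
\begin{enumerate}
\item For $x_1, \dots, x_m \in X$ the set $\bigcup_i D_{x_i} \setminus \bigcap_i D_{x_i}$ is finite, and it can be partitioned into at most $mn$ chains with respect to inclusion.
\item For an automorphism $g$ of $X$ the sets $D_x \setminus D_{gx}$ and $D_{gx} \setminus D_x$ have the same size.
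\end{enumerate}
\end{lem}

\begin{proof}
The hyperplane of a member of $D_x \setminus D_y$ meets the segment from $x$ to $y$, so $D_x \setminus D_y$ is finite.
Two of its members are nested if their hyperplanes are disjoint.
Hence its antichains have at most $n$ members, and by Dilworth's theorem~\cite{Di} it is a union of $n$ chains.
The set in (1) is the union of the $m$ sets $D_{x_i} \setminus D_{x_{i+1}}$, with indices taken modulo $m$, and (1) follows.

A hyperplane contributes exactly one member to $D_x$, unless it passes through $x$, in which case it contributes none.
The same number of hyperplanes pass through $x$ and $gx$, which gives (2).
\end{proof}

Every automorphism of $X$ either fixes a point or translates along a geodesic line~\cite{Br}.
Such a point or line can be found in any non-empty closed convex invariant subset~\cite[Proposition II.6.2]{BH}.

\subsection{Lattices}

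Let $\Bbbk$ be an infinite field, let $\cO = \Bbbk[[t]]$ and $F = \Bbbk((t))$, and let $\val$ be the valuation of $F$.
A \textit{lattice} in a finite-dimensional $F$-vector space is a finitely generated $\cO$-submodule which spans it.
The homothety classes of lattices in $F^N$ are the vertices of the Bruhat-Tits building of $\op{SL}_N(F)$.
For a lattice $L$ in $F^N$ we denote by $\val \det L$ the valuation of the determinant of a basis of $L$.

We shall treat submodules of an arbitrary $\Bbbk[t]$-module $V$ in a similar way.
For submodules $U_1, \dots, U_m$ of $V$ we put
\[ S(U_1, \dots, U_m) = (U_1 + \dots + U_m) / (U_1 \cap \dots \cap U_m). \]
We call them \textit{commensurable} if this quotient is finite-dimensional over $\Bbbk$ and $t$ acts nilpotently on it.
The quotient is then an $\cO$-module, and its \textit{width} is its least number of generators.
The width equals the dimension of the cokernel of $t$, and also that of the kernel of $t$.
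So it does not increase on passing to submodules or quotients.
The \textit{index} of commensurable submodules is
\[ [U : U'] = \dim U / (U \cap U') - \dim U' / (U \cap U'). \]
It satisfies $[U : U''] = [U : U'] + [U' : U'']$.
For lattices in $F^N$ we have $[L : L'] = \val \det L' - \val \det L$.

Suppose that $U_1, \dots, U_N$ are commensurable and that all the indices $[U_i : U_j]$ vanish.
Repetitions are allowed.
With $W = \bigcap_i U_i$ we define
\[ \varphi(U_1, \dots, U_N) = \max_{v_i \in U_i} \, \bigl[ W + \Bbbk[t] v_1 + \dots + \Bbbk[t] v_N : U_1 \bigr]. \]
This integer is symmetric in its arguments.
It depends only on the module $S(U_1, \dots, U_N)$ together with its submodules $U_i / W$.

\begin{lem} \label{lem_det}
If $L_1, \dots, L_N$ are lattices in $F^N$ whose indices vanish, then
\[ \varphi(L_1, \dots, L_N) = \val \det L_1 - \min_{v_i \in L_i} \val \det (v_1, \dots, v_N). \]
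\end{lem}

\begin{proof}
Let $W = \bigcap_i L_i$.
For $v_i \in L_i$ the module $L = W + \sum_i \Bbbk[t] v_i$ is a lattice containing $v_1, \dots, v_N$.
Hence $\val \det L \leq \val \det (v_1, \dots, v_N)$, and the left hand side of the formula is at least the right hand side.

Conversely, $L$ is generated by the $v_i$ and a basis of $W$.
By Nakayama's lemma $N$ of these generators form a basis of $L$.
Leave those $v_i$ which occur in this basis in their positions, and put the chosen elements of $W$ in the remaining positions.
Since $W \subset L_i$ for all $i$, this gives $v_i' \in L_i$ with $\val \det (v_1', \dots, v_N') = \val \det L$.
\end{proof}

\begin{lem} \label{lem_plucker}
Let $U_0, \dots, U_3$ be commensurable submodules whose indices vanish, and suppose that $S(U_0, \dots, U_3)$ has width at most $N$.
Let $K$ be a list of $N - 2$ terms, each of which is one of the $U_i$, and put $d_{ij} = \varphi(K, U_i, U_j)$.
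Then two of the three numbers
\[ d_{01} + d_{23}, \qquad d_{02} + d_{13}, \qquad d_{03} + d_{12} \]
are equal.
\end{lem}

\begin{proof}
Choose a surjection $\cO^N \to S(U_0, \dots, U_3)$, and let $L_i$ be the inverse image of the submodule given by $U_i$.
The $L_i$ are lattices in $F^N$ whose indices vanish.
Replacing each $U_i$ by $L_i$ does not change the numbers $d_{ij}$.

Choose a vector in each term of $K$, and vectors $w_i \in L_i$ for $i = 0, \dots, 3$.
Let $\Delta_{ij}$ be the determinant of the first $N - 2$ vectors followed by $w_i$ and $w_j$.
For $i < j$ let $e_{ij}$ be the least valuation of $\Delta_{ij}$ over all choices.
The coefficient of $t^{e_{ij}}$ in $\Delta_{ij}$ is a non-zero polynomial in the residues of the chosen vectors, where the residue of a vector of $L_l$ is its class in $L_l / t L_l$.
As $\Bbbk$ is infinite, one choice realizes all six minima.
In the Pl\"ucker relation
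\[ \Delta_{01} \Delta_{23} - \Delta_{02} \Delta_{13} + \Delta_{03} \Delta_{12} = 0 \]
two of the three terms must have the same valuation.
By Lemma~\ref{lem_det} we have $d_{ij} = \val \det L_0 - e_{ij}$, and the lemma follows.
\end{proof}

\subsection{Semilinear maps}

We call an additive bijection of a $\Bbbk[t]$-module \textit{semilinear} if it commutes with $t$ and is semilinear with respect to some automorphism of $\Bbbk$.
Such a map preserves widths, indices and the function $\varphi$.
For an $F$-vector space we require semilinearity with respect to the automorphism of $F$ obtained by acting on coefficients.

By a \textit{ramified extension} we mean the extension of scalars from $\Bbbk[t]$ to $\Bbbk[t^{1/R}]$ for some $R \geq 1$, after which we rename $t^{1/R}$ as $t$.
Semilinear maps extend by fixing the new variable.
This operation commutes with sums, intersections and quotients.
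It preserves widths and multiplies indices by $R$.

The next lemma is a form of the Dieudonn\'e-Manin slope decomposition~\cite{Ma}.
We include the proof.

\begin{lem} \label{lem_slope}
Let $\alpha$ and $\gamma$ be commuting semilinear maps of a finite-dimensional $F$-vector space $E$, and suppose that $\alpha$ preserves a lattice.
After a ramified extension there are a basis $b_1, \dots, b_r$ of $E$ and integers $a_1, \dots, a_r$ such that the lattice $\Lambda = \bigoplus_j \cO b_j$ satisfies
\[ \alpha^l \gamma^m \Lambda = \bigoplus_{j = 1}^r t^{-m a_j} \cO b_j \qquad \text{for all $l, m \in \Z$.} \]
\end{lem}

\begin{proof}
We first consider $\gamma$ alone, and assume $E \neq 0$.
For each vector $v$ of a fixed basis take the relation $\gamma^d v = \sum_{i < d} c_i \gamma^i v$ with $d$ minimal.
Some $c_i$ is non-zero, and we put $a(v) = \max_i (- \val c_i) / (d - i)$.
After a ramified extension these numbers are integers.
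Let $a$ be the largest of them, and let $\psi = t^a \gamma$.
The relations become
\[ \psi^d v = \sum_{i < d} t^{a(d - i)} c_i \, \psi^i v, \]
with coefficients in $\cO$.
So the vectors $\psi^i v$ generate a lattice $L$ with $\psi L \subset L$.

If $a(v) = a$, then one of the coefficients is a unit.
Then $\psi^d$ is non-zero on the $d$-dimensional $\Bbbk$-vector space obtained by reducing $\bigoplus_{i < d} \cO \psi^i v$ modulo $t$, so $\psi$ is not nilpotent there.
Thus the powers of $\psi$ do not tend to zero on $L$.
Apply Fitting's lemma to the modules $L / t^m L$ and pass to the limit.
We obtain a $\psi$-invariant decomposition $L = L' \oplus L''$ such that $\psi L' = L'$ and the powers of $\psi$ tend to zero on $L''$.
In particular $L' \neq 0$.
By induction on the dimension, applied to the span of $L''$, after a further ramified extension we have
\[ E = \bigoplus_{a \in \Z} E_a, \]
where $E_a$ contains a lattice $\Lambda_a$ with $\gamma \Lambda_a = t^{-a} \Lambda_a$.

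The subspace $E_a$ consists of the vectors $v$ for which $\{ (t^a \gamma)^m v : m \in \Z \}$ is bounded.
Hence $\alpha E_a = E_a$.
Since $\alpha$ preserves a lattice, the module $\sum_{l \in \Z} \alpha^l \Lambda_a$ is bounded, and so it is a lattice in $E_a$.
It is preserved by $\alpha$ and by $t^a \gamma$.
Bases of these lattices together form the required basis.
\end{proof}

\section{Pl\"ucker functions} \label{sec_pl}

Let $G$ be a group and let $N \geq 2$.
We write multisets in $G$ additively, so that $m [g]$ stands for $m$ copies of $g$.
A \textit{Pl\"ucker function of degree $N$} on $G$ is a real function $f$ on the multisets of size $N$ with at most four distinct elements which satisfies the following two conditions.
\begin{enumerate}
\item The function $f$ is invariant under left translation by $G$.
\item Let $g_0, \dots, g_3 \in G$, let $K = \sum_i m_i [g_i]$ have size $N - 2$, and put $d_{ij} = f(K + [g_i] + [g_j])$.
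Then two of the numbers $d_{01} + d_{23}$, $d_{02} + d_{13}$, $d_{03} + d_{12}$ are equal.
\end{enumerate}

Let $\mu, \lambda \in G$ commute.
We compute $H_*(G; \Q)$ from the complex spanned by the $G$-orbits of tuples of elements of $G$.
The cycle
\[ T = (1, \mu, \mu \lambda) - (1, \lambda, \mu \lambda) \]
represents the image of a generator of $H_2(\Z^2)$.
We say that $\mu$ and $\lambda$ form a \textit{null-homologous pair} if $T$ is a boundary.
In that case $\mu$ and $\lambda^{-1}$ also form a null-homologous pair.

For a Pl\"ucker function $f$ and $0 \leq i \leq N$ we put
\[ A_i = f \bigl( (N - i) [1] + i [\mu] \bigr), \qquad B_i = f \bigl( (N - i) [1] + i [\lambda] \bigr). \]
By invariance, $A_0$, $A_N$, $B_0$ and $B_N$ are all equal to $f(N[1])$.
Consider the conditions
\begin{equation} \label{eq_flat}
\begin{aligned}
f(N [1]) &= 0, \\
f(m_0 [1] + m_1 [\mu] + m_2 [\mu \lambda]) &= A_{m_1 + m_2} + B_{m_2}, \\
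f(m_0 [1] + m_1 [\lambda] + m_2 [\mu \lambda]) &= B_{m_1 + m_2} + A_{m_2},
\end{aligned}
\end{equation}
where $m_0 + m_1 + m_2 = N$.
We say that \textit{$f$ has slope $\theta$} if these conditions hold, the vector $A = (A_i)$ is non-zero, and $B = \theta A$.

\begin{prop} \label{prop_bound}
Let $\mu, \lambda$ be a null-homologous pair in $G$.
There is a constant $C_0$ with the following property.
If a Pl\"ucker function of degree $N$ has a non-zero rational slope $\theta$, then the numerator and the denominator of $\theta$ in lowest terms have absolute value at most $C_0^{N^3}$.
\end{prop}

We fix a $3$-chain $z$ with $\partial z = T$, and let $\ell$ be the number of its simplices.
Let $\mathcal{S}$ be the set of $G$-orbits of multisets of size $N$ supported on a simplex of $z$ or of $T$.
Then
\[ |\mathcal{S}| \leq (\ell + 2) \binom{N + 3}{3} \leq 2 (\ell + 2) N^3. \]
Let $f$ be a Pl\"ucker function of slope $\theta$, and regard it as a vector in $\R^{\mathcal{S}}$.
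For each simplex $(g_0, \dots, g_3)$ of $z$ and each $(m_0, \dots, m_3)$ with sum $N - 2$, select one equality which $f$ satisfies according to (2).
Let $\mathcal{L} \subset \R^{\mathcal{S}}$ be the linear subspace defined by the selected equations and by \eqref{eq_flat}.
It contains $f$.
For $x \in \mathcal{L}$ we define $A(x)$ and $B(x)$ by the same formulas as for $f$, and we define $u(x), v(x) \in \R^N$ by
\[ u_i = A_i - A_{i - 1}, \qquad v_i = B_i - B_{i - 1}. \]
Note that $\sum_i u_i = \sum_i v_i = 0$.

\begin{lem} \label{lem_iso}
For all $x, x' \in \mathcal{L}$ we have $\langle u(x), v(x') \rangle = \langle u(x'), v(x) \rangle$, where $\langle \cdot , \cdot \rangle$ is the standard inner product of $\R^N$.
\end{lem}

\begin{proof}
We combine $x$ and $x'$ into a function $y = (x, x')$ with values in $\R^2$, and in this proof we regard $A_i$, $B_i$, $u_i$, $v_i$ as elements of $\R^2$.
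For $a, b, c \in \R^2$ put
\[ \tau(a, b, c) = a \wedge b + b \wedge c + c \wedge a = (a - b) \wedge (b - c). \]
This vanishes if two of the arguments are equal.
It is also the coboundary of the function $(a, b) \mapsto a \wedge b$.
For a multiset $K$ of size $N - 2$ put
\[ \tau_K(g_0, g_1, g_2) = \tau \bigl( y(K + [g_1] + [g_2]), \ y(K + [g_2] + [g_0]), \ y(K + [g_0] + [g_1]) \bigr), \]
and define
\[ \omega(g_0, g_1, g_2) = \sum_{m_0 + m_1 + m_2 = N - 2} \tau_{m_0 [g_0] + m_1 [g_1] + m_2 [g_2]} (g_0, g_1, g_2). \]
This is defined on the faces of the simplices of $z$ and on the two triangles of $T$, and it depends only on their $G$-orbits.

We claim that $\omega(\partial \sigma) = 0$ for each simplex $\sigma = (g_0, \dots, g_3)$ of $z$.
Let $\sigma_i$ be the face omitting $g_i$.
For $K = \sum_i m_i [g_i]$ of size $N - 2$ and $d_{ij} = y(K + [g_i] + [g_j])$, expanding both sides gives
\begin{equation} \label{eq_oct}
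\sum_{i = 0}^3 (-1)^i \tau_K(\sigma_i) = \tau(d_{01} + d_{23}, \ d_{02} + d_{13}, \ d_{03} + d_{12}).
\end{equation}
The right hand side vanishes, because $x$ and $x'$ satisfy the same selected equation.
We sum \eqref{eq_oct} over all $(m_0, \dots, m_3)$.
The terms $(-1)^i \tau_K(\sigma_i)$ with $m_i = 0$ add up to $\omega(\partial \sigma)$.
In each of the other terms we can write $K = K' + [g_i]$, where $K'$ has size $N - 3$.
For a fixed $K'$ put $e_j = y(K' + \sum_{l \neq j} [g_l])$.
The four terms belonging to $K'$ add up to
\[ \tau(e_1, e_2, e_3) - \tau(e_0, e_2, e_3) + \tau(e_0, e_1, e_3) - \tau(e_0, e_1, e_2), \]
which is zero since $\tau$ is a coboundary.
This proves the claim.
Hence $\omega(T) = \omega(\partial z) = 0$.

We now compute $\omega(T)$ from \eqref{eq_flat}.
Consider the term of $\omega(1, \mu, \mu \lambda)$ indexed by $(m_0, m_1, m_2)$, and put $i = m_1 + m_2 + 2$ and $j = m_2 + 1$.
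This term is
\[ \tau(A_i + B_j, \ A_{i - 1} + B_j, \ A_{i - 1} + B_{j - 1}) = u_i \wedge v_j, \]
and $(i, j)$ runs over the pairs with $1 \leq j < i \leq N$.
In the same way $\omega(1, \lambda, \mu \lambda) = \sum_{j < i} v_i \wedge u_j$.
Since $\sum_i u_i = 0$, we obtain
\[ 0 = \omega(T) = \sum_{i \neq j} u_i \wedge v_j = - \sum_{i = 1}^N u_i \wedge v_i, \]
which is the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_bound}]
For $s \in \R$ put $\mathcal{L}_s = \{ x \in \mathcal{L} : B(x) = s A(x) \}$.
Each $\mathcal{L}_s$ contains the subspace $\mathcal{N} = \{ x \in \mathcal{L} : A(x) = B(x) = 0 \}$, and $u(x) \neq 0$ for $x \in \mathcal{L}_s \setminus \mathcal{N}$.
If $x \in \mathcal{L}_s$ and $x' \in \mathcal{L}_{s'}$, then Lemma~\ref{lem_iso} gives
\[ (s - s') \langle u(x), u(x') \rangle = 0. \]
Hence $\mathcal{L}_s = \mathcal{N}$ for all but at most $N$ values of $s$.
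The number $\theta$ is one of the exceptions, because $f \in \mathcal{L}_\theta \setminus \mathcal{N}$.

The space $\mathcal{L}_s$ is the kernel of a matrix with $|\mathcal{S}|$ columns and entries in $\Z[s]$.
In each row the absolute values of all the coefficients add up to at most $4$.
The rank of this matrix drops at $s = \theta$, so $\theta$ is a root of a non-zero minor.
This minor is an integer polynomial whose coefficients have absolute value at most $4^{|\mathcal{S}|}$.
The denominator of $\theta$ divides its leading coefficient, and the numerator divides its lowest non-zero coefficient.
So we may take $C_0 = 4^{2 (\ell + 2)}$.
\end{proof}

\section{Proof of the main theorem} \label{sec_proof}

The torus $\partial M$ bounds in $M$, so a basis of $\pi_1 \partial M$ gives a null-homologous pair in $\pi_1 M$.
This is all that we use about $M$, and Theorem~\ref{thm_main} is a special case of the following statement.

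\begin{thm} \label{thm_group}
Let $\mu, \lambda$ be a null-homologous pair in a group $G$.
There is a constant $C$ with the following property.
Suppose that $G$ acts on a $\op{CAT}(0)$ cube complex $X$ of dimension at most $n$, and that $p$ and $q$ are coprime integers.
If $\alpha = \mu^p \lambda^q$ fixes a point and $P = \langle \mu, \lambda \rangle$ does not, then $|p|, |q| \leq C^{n^3}$.
\end{thm}

We may assume $pq \neq 0$.
Replacing $\lambda$ by $\lambda^{-1}$ if necessary, we may also assume $pq < 0$.
Let $\kappa \colon \Z^2 \to \Z$ be the epimorphism sending the standard generators, which correspond to $\mu$ and $\lambda$, to $|q|$ and $|p|$.
Its kernel is generated by the element corresponding to $\alpha$.
Let $\gamma \in P$ be the image of an element on which $\kappa$ equals $1$.
Then $\alpha$ and $\gamma$ generate $P$, and
\begin{equation} \label{eq_kappa}
\mu \in \langle \alpha \rangle \gamma^{|q|}, \qquad \lambda \in \langle \alpha \rangle \gamma^{|p|}.
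\end{equation}

The proof has three steps.
We first construct a $\Bbbk[t]$-module with a semilinear action of $G$.
Next we find a submodule whose translates under $P$ behave like lattices in a single apartment.
Finally we show that this submodule gives a Pl\"ucker function of degree $8n$ and slope $|p| / |q|$.

\subsection{Construction of a module}

Let $\Bbbk$ be the field of rational functions over $\Q$ in independent variables $c_{h, h'}$, one for each pair of half-spaces with $h \subsetneq h'$.
The group $G$ acts on $\Bbbk$ by $g(c_{h, h'}) = c_{gh, gh'}$.
For $x \in X$ let $U_x$ be the vector space of all formal sums
\[ \sum_{h \in D_x} v_h e_h, \qquad v_h \in \Bbbk, \]
possibly with infinitely many non-zero terms.
Let $V = \sum_{x \in X} U_x$, the sum being taken in the space of all formal sums of the symbols $e_h$.
We define
\[ t \Bigl( \sum_h v_h e_h \Bigr) = \sum_{h'} \Bigl( \sum_{h \subsetneq h'} c_{h, h'} v_h \Bigr) e_{h'}. \]
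For an element of $U_x$ the inner sum is finite.
Indeed, if $y \notin h'$, then only members of $D_x \setminus D_y$ contribute to it.
Moreover $t U_x \subset U_x$, since a half-space containing a member of $D_x$ belongs to $D_x$.
Thus $V$ is a $\Bbbk[t]$-module and the $U_x$ are submodules.
The formula
\[ g \Bigl( \sum_h v_h e_h \Bigr) = \sum_h g(v_h) e_{gh} \]
defines an action of $G$ on $V$ by semilinear maps, and $g U_x = U_{gx}$.

\begin{lem} \label{lem_width}
\begin{enumerate}
\item For $x_1, \dots, x_m \in X$ the submodules $U_{x_i}$ are commensurable, and $S(U_{x_1}, \dots, U_{x_m})$ has width at most $mn$.
\item For $x \in X$ and $g \in G$ we have $[U_x : g U_x] = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
The module in (1) has a basis indexed by the finite set $Q = \bigcup_i D_{x_i} \setminus \bigcap_i D_{x_i}$.
In this basis $t$ acts by the matrix with entry $c_{h, h'}$ if $h \subsetneq h'$, and entry $0$ otherwise.
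This matrix is nilpotent.
By Lemma~\ref{lem_chains} we can partition $Q$ into at most $mn$ chains.
Specialize $c_{h, h'}$ to $1$ if $h'$ is the successor of $h$ in one of these chains, and to $0$ otherwise.
The resulting matrix has corank at most $mn$.
Specialization cannot increase the rank, so the cokernel of $t$ has dimension at most $mn$.
This proves (1), and (2) follows from Lemma~\ref{lem_chains}~(2).
\end{proof}

\subsection{Construction of a lattice}

The fixed set of $\alpha$ in $X$ is non-empty, closed, convex and $\gamma$-invariant, and $\gamma$ fixes none of its points.
Hence it contains a geodesic line along which $\gamma$ translates.
Choose a point $o$ on this line, and put $o_m = \gamma^m o$.
The submodules
\[ U_+ = \sum_{m \in \Z} U_{o_m}, \qquad U_- = \bigcap_{m \in \Z} U_{o_m} \]
are $P$-invariant.
Let $E = U_+ / U_-$ and $\Lambda_m = U_{o_m} / U_-$.
Then $\alpha \Lambda_m = \Lambda_m$ and $\gamma \Lambda_m = \Lambda_{m + 1}$.

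\begin{lem} \label{lem_axis}
The module $E$ is a non-zero $F$-vector space of dimension at most $4n$, on which $P$ acts by semilinear maps, and each $\Lambda_m$ is a lattice.
For every lattice $\Lambda$ in $E$ and all sufficiently large $m$ we have
\begin{equation} \label{eq_sandwich}
\Lambda_m \cap \Lambda_{-m} \subset \Lambda \subset \Lambda_m + \Lambda_{-m}.
\end{equation}
\end{lem}

\begin{proof}
Consider the half-spaces which contain some but not all of the points $o_m$.
There are such half-spaces, because the sequence $(o_m)$ is unbounded.
Hence $E \neq 0$.
By convexity each of them is either \textit{forward}, which means that it contains $o_m$ exactly for $m \geq m_0$ with some $m_0$, or \textit{backward}, which means that it contains $o_m$ exactly for $m \leq m_0$.
A forward half-space and a backward half-space are never nested.
Therefore we have decompositions of $\Bbbk[t]$-modules
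\[ E = E^+ \oplus E^-, \qquad \Lambda_m = \Lambda_m^+ \oplus \Lambda_m^- \]
into the sums supported on forward and on backward half-spaces.

The modules $\Lambda_m^+$ increase with $m$.
Their union is $E^+$ and their intersection is zero.
For $l < m$ we have
\[ \Lambda_m^+ / \Lambda_l^+ \cong (U_{o_m} + U_{o_l}) / U_{o_l}, \]
which has finite length and width at most $2n$ by Lemma~\ref{lem_width}.
Since we allow infinite formal sums, $\Lambda_m^+$ is the inverse limit of these quotients as $l \to - \infty$.
In particular it is an $\cO$-module, and the elements of $P$ act semilinearly over $\cO$.
The cokernels of $t$ on the quotients stabilize.
Hence at most $2n$ elements of $\Lambda_m^+$ generate all the quotients, by Nakayama's lemma, and then they generate $\Lambda_m^+$, by the completeness of $\cO$.

The torsion submodules of the $\Lambda_m^+$ are thus finite-dimensional over $\Bbbk$.
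They increase with $m$, and they all have the same dimension because $\gamma$ maps each onto the next.
So they coincide, and they lie in $\bigcap_m \Lambda_m^+ = 0$.
Thus each $\Lambda_m^+$ is free of rank at most $2n$.

We now use Chevalley's lemma: in a finitely generated $\cO$-module $L$, a descending sequence of submodules with zero intersection is eventually contained in $tL$.
It gives $l > 0$ with $\Lambda_{-l}^+ \subset t \Lambda_0^+$.
Applying powers of $\gamma$, we obtain
\[ \Lambda_m^+ \subset t \Lambda_{m + l}^+ \qquad \text{for all $m \in \Z$.} \]
Hence $t$ is bijective on $E^+$, and $E^+ = \Lambda_0^+ \otimes_{\cO} F$.
It also follows that for each $j$ we have $\Lambda_{-m}^+ \subset t^j \Lambda_0^+$ and $t^{-j} \Lambda_0^+ \subset \Lambda_m^+$ when $m$ is large.

The same arguments apply to $E^-$, with $\gamma^{-1}$ in place of $\gamma$.
For $m \geq 0$ we have $\Lambda_m \cap \Lambda_{-m} = \Lambda_{-m}^+ \oplus \Lambda_m^-$ and $\Lambda_m + \Lambda_{-m} = \Lambda_m^+ \oplus \Lambda_{-m}^-$.
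So \eqref{eq_sandwich} holds for the lattices $t^j \Lambda_0$, and hence for all lattices.
\end{proof}

We apply Lemma~\ref{lem_slope} to $E$, and we make the same ramified extension of $V$ and of all the submodules introduced so far.
The conclusions of Lemmas~\ref{lem_width} and~\ref{lem_axis} remain valid.
We obtain a lattice $\Lambda = \bigoplus_{j = 1}^r \cO b_j$ in $E$, where $r \leq 4n$, and integers $a_j$ such that
\begin{equation} \label{eq_apartment}
\alpha^l \gamma^m \Lambda = \bigoplus_{j = 1}^r t^{-m a_j} \cO b_j.
\end{equation}
The $a_j$ are not all zero.
Otherwise the lattices $\Lambda_m = \gamma^m \Lambda_0$ would lie in a bounded set, whereas their sum is $E$.
Let $U \subset U_+$ be the inverse image of $\Lambda$.

\begin{lem} \label{lem_U}
For $g_0, \dots, g_3 \in G$ the submodules $g_i U$ are commensurable, their indices vanish, and $S(g_0 U, \dots, g_3 U)$ has width at most $8n$.
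Moreover $a_1 + \dots + a_r = 0$.
\end{lem}

\begin{proof}
By \eqref{eq_sandwich} there is $m$ with
\[ U_{o_m} \cap U_{o_{-m}} \subset U \subset U_{o_m} + U_{o_{-m}}. \]
Hence $S(g_0 U, \dots, g_3 U)$ is a subquotient of the module which Lemma~\ref{lem_width} associates to the eight points $g_i o_{\pm m}$.
This gives the commensurability and the bound on the width.
The module $U$ is commensurable with $U_o$, and for $g \in G$ we have
\[ [U : gU] = [U : U_o] + [U_o : g U_o] + [g U_o : gU] = [U_o : g U_o] = 0. \]
Finally, \eqref{eq_apartment} gives $a_1 + \dots + a_r = [\gamma \Lambda : \Lambda] = [\gamma U : U] = 0$.
\end{proof}

\subsection{Construction of a Pl\"ucker function}

Put $N = 8n$, and define
\[ f([g_1] + \dots + [g_N]) = \varphi(g_1 U, \dots, g_N U). \]
This function is invariant under left translation, because $G$ acts by semilinear maps.
By Lemmas~\ref{lem_plucker} and~\ref{lem_U} it is a Pl\"ucker function of degree $N$.

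We compute $f$ on multisets in $P$.
Add $N - r$ basis vectors $b_j$ with $a_j = 0$, and renumber so that $a_1 \geq \dots \geq a_N$.
For $m \in \Z$ let
\[ L(m) = \bigoplus_{j = 1}^N t^{-m a_j} \cO b_j \subset F^N. \]
By Lemma~\ref{lem_U} we have $\val \det L(m) = 0$.
Let $g_i \in \langle \alpha \rangle \gamma^{n_i}$ for $i = 1, \dots, N$, where $n_1 \geq \dots \geq n_N$.
By \eqref{eq_apartment} there is an isomorphism from $S(g_1 U, \dots, g_N U)$ to $S(L(n_1), \dots, L(n_N))$ which matches the distinguished submodules.
Lemma~\ref{lem_det} and the rearrangement inequality therefore give
\[ f([g_1] + \dots + [g_N]) = \max_{\sigma} \sum_{i = 1}^N a_{\sigma(i)} n_i = \sum_{i = 1}^N a_i n_i, \]
where $\sigma$ runs over the permutations of $\{1, \dots, N\}$.

By \eqref{eq_kappa} the exponents $n_i$ belonging to $1$, $\mu$, $\lambda$ and $\mu \lambda$ are $0$, $|q|$, $|p|$ and $|p| + |q|$.
Substituting them, we find that \eqref{eq_flat} holds, with
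\[ A_i = |q| \, (a_1 + \dots + a_i), \qquad B_i = |p| \, (a_1 + \dots + a_i). \]
The vector $A$ is non-zero, since the $a_j$ are not all zero.
Thus $f$ has slope $|p| / |q|$, and Proposition~\ref{prop_bound} yields
\[ |p|, |q| \leq C_0^{512 n^3}. \]
Taking for $C_0$ the larger of the constants for the pairs $\mu, \lambda$ and $\mu, \lambda^{-1}$, we obtain Theorem~\ref{thm_group}, and with it Theorem~\ref{thm_main}.
\qed

\subsection{Proofs of the corollaries} \label{subsec_cor}

\begin{proof}[Proof of Corollary~\ref{cor_dim}]
By Thurston's hyperbolic Dehn filling theorem~\cite{T}, for all but finitely many $\alpha$ the manifold $M(\alpha)$ is hyperbolic and the core of the filling solid torus is a closed geodesic.
Then the image of $\pi_1 \partial M$ in $\pi_1 M(\alpha)$ is infinite.
Suppose that $\pi_1 M(\alpha)$ acts properly on a $\op{CAT}(0)$ cube complex of dimension $n$.
In the resulting action of $\pi_1 M$ the element $\alpha$ acts trivially, while $\pi_1 \partial M$ has no fixed point.
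So $\alpha$ is detected in dimension $n$, and Theorem~\ref{thm_main} gives $\log |\alpha| \leq n^3 \log C$.
\end{proof}

Let $\partial M$ be incompressible, and let $\Sigma$ be a compact surface with non-empty boundary which is properly immersed in $M$.
It is \textit{essential} if its components are $\pi_1$-injective and no essential arc in $\Sigma$ is homotopic into $\partial M$ relative to its endpoints.
It has \textit{boundary slope} $\alpha$ if each of its boundary curves represents a non-zero power of $\alpha$.
The universal covers of its components lift to the universal cover $\widetilde M$, and we call the images of the lifts \textit{sheets}.
The surface has the \textit{$k$-plane property} if the lifts are embeddings and any $k$ sheets include two which are disjoint.

\begin{proof}[Proof of Corollary~\ref{cor_planes}]
Let $\Sigma$ be essential, with boundary slope $\alpha$ and the $k$-plane property.
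The sheets form a locally finite family, and each of them separates $\widetilde M$ into two parts.
Sageev's construction~\cite{Sa} (see also \cite{N}) gives an action of $\pi_1 M$ on a $\op{CAT}(0)$ cube complex $X$ of dimension at most $k - 1$.
A point of $\widetilde M$ lying on no sheet determines a vertex of $X$.
The combinatorial distance between two such vertices is the number of sheets separating the two points.

Choose such a point $x$ in the plane $\Pi \subset \partial \widetilde M$ stabilized by $\pi_1 \partial M$, and let $o$ be the corresponding vertex.
Since $\Sigma$ is essential, a sheet which meets $\Pi$ does so in a single line.
Some non-zero power $\alpha^l$ preserves all these lines and their sides.
No sheet separates $x$ from $\alpha^l x$, and so $\alpha^l o = o$.
Thus $\alpha$ has a bounded orbit in $X$, and hence a fixed point.

Now let $\alpha, \gamma$ be a basis of $\pi_1 \partial M$.
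The number of lines separating $x$ from $\gamma^m x$ in $\Pi$ tends to infinity with $m$.
These lines belong to distinct sheets, each of which separates the two points in $\widetilde M$.
So the orbit of $o$ under $\gamma$ is unbounded, and $\pi_1 \partial M$ has no fixed point.
Therefore $\alpha$ is detected in dimension $k - 1$, and Theorem~\ref{thm_main} applies.
\end{proof}

\begin{rem}
For hyperbolic $M$ the proof of Corollary~\ref{cor_dim}, together with \cite{BW}, shows that all but finitely many slopes are detected in some dimension.
So the bound in Theorem~\ref{thm_main} must depend on $n$.
We do not know whether the exponent $3$ is optimal.
\end{rem}

\begin{rem}
If a subgroup of index $d$ in a group acts properly on $X$, then the whole group acts properly on $X^d$.
So in the situation of Corollary~\ref{cor_dim}, if the fundamental group of a $d$-fold cover of $M(\alpha)$ has cubical dimension $n$, then $dn \geq c \, (\log |\alpha|)^{1/3}$.
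Our argument does not decide whether every closed hyperbolic $3$-manifold has some finite cover whose fundamental group has cubical dimension below a universal bound.
\end{rem}

\end{document}
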